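\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\g{\mathfrak g}
\newcommand\Z{\mathbb Z}
\newcommand\B{\mathcal B}
\newcommand\F{\mathcal F}
\newcommand\N{\mathcal N}
\newcommand\paths{\mathcal P}
\newcommand\weyl{\mathfrak w}
\newcommand\bi{\mathbf i}
\newcommand\bj{\mathbf j}
\newcommand\ba{\mathbf a}
\newcommand\bx{\mathbf x}
\newcommand\eps{\varepsilon}
\newcommand\tf{\tilde f}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\ch{char}
\DeclareMathOperator\res{res}
\DeclareMathOperator\str{str}
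\DeclareMathOperator\Hom{Hom}

\begin{document}
\title{Kostant--Kumar modules over arbitrary Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kushwaha, Raghavan, and Viswanath found a path model for Kostant--Kumar modules over Kac--Moody algebras that are of finite type or symmetric. We prove their path model, and the accompanying decomposition rule, for every generalised Cartan matrix, symmetrizable or not, and in a form valid over the integers.

Two further results are proved on the way, again for every generalised Cartan matrix. First, integrable highest weight modules are irreducible and unitarizable, and the Gabber--Kac theorem holds. Second, the tensor product of a highest weight line with a Demazure module has a Demazure flag. Both rest on a basis, constructed by Frobenius splitting, that takes the place of the dual canonical basis.
\end{abstract}

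\maketitle
\tableofcontents

\section{Description of the results}
\noindent
Let $\g$ be the complex Lie algebra given by the Chevalley--Serre presentation of a generalised Cartan matrix, and $W$ its Weyl group. We do not assume that the matrix is symmetrizable. For a dominant integral weight $\lambda$, we write $V_\lambda$ for the largest integrable module generated by a highest weight vector $v_\lambda$ of weight $\lambda$, and $W_\lambda$ for the stabiliser of $\lambda$. Given a second such weight $\mu$ and $w\in W$, the \emph{Kostant--Kumar module} (KK module) is
\[
K(\lambda,w,\mu):=U\g\,(v_\lambda\otimes v_{w\mu})\subseteq V_\lambda\otimes V_\mu ,
\]
where $v_{w\mu}$ is an extremal vector of weight $w\mu$.

Let $\paths_\mu$ be the set of Lakshmibai--Seshadri (LS) paths of shape $\mu$. Let $\paths_\mu(w)$ consist of those with initial direction $\leq wW_\mu$, and $\paths_\mu^\lambda(w)$ of those $\pi\in\paths_\mu(w)$ for which $\lambda+\pi(t)$ is dominant for all $t$. Kushwaha, Raghavan, and Viswanath \cite{KRV} attach to a concatenation $\pi\star\pi'\in\paths_\lambda\star\paths_\mu$ the element
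\[
\weyl(\pi\star\pi'):=\min\bigcup_{u\leq\tau^{-1}}W_\lambda\,u\,\tau'\,W_\mu ,
\]
where $\tau$ lifts the final direction of $\pi$ and $\tau'$ lifts the initial direction of $\pi'$. They let $\paths(\lambda,w,\mu)$ be the set of concatenations with $\weyl\leq w$. Their main theorem \cite[Theorem~7.1]{KRV} says that, if $\g$ is of finite type or symmetric, then
\begin{equation}\label{e:model}
\ch K(\lambda,w,\mu)=\sum_{\eta\in\paths(\lambda,w,\mu)}e^{\eta(1)} .
\end{equation}
They deduce it from the following rule, which goes back to Joseph \cite{J06}:
\begin{equation}\label{e:rule}
K(\lambda,w,\mu)\cong\bigoplus_{\pi\in\paths_\mu^\lambda(w)}V_{\lambda+\pi(1)} .
\end{equation}

Our main result (Theorem~\ref{t:main}) is that \eqref{e:model} and \eqref{e:rule} hold with no hypothesis on $\g$. Over $\Z$, and hence over any field, \eqref{e:model} remains true and the direct sum in \eqref{e:rule} becomes a filtration by Weyl modules. The proof uses two theorems that hold in the same generality:
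\begin{itemize}
\item Every $V_\lambda$ is irreducible and unitarizable, and $\g$ has no non-zero ideal meeting the Cartan subalgebra trivially (Theorem~\ref{t:irred}). So our $\g$ is the algebra of Kac's book \cite{Kac}, and \eqref{e:model} and \eqref{e:rule} are statements about irreducible modules.
\item The tensor product of the line through $v_\lambda$ with a Demazure submodule of $V_\mu$ has a filtration whose quotients are Demazure modules, even over $\Z$ (Theorem~\ref{t:flag}).
\end{itemize}

For symmetrizable matrices the first statement is due to Kac, Gabber--Kac, and Kac--Peterson (see \cite{GK,Kac}), and its proof uses the invariant bilinear form. In general, Kumar \cite{Ku} and Mathieu \cite{M88} proved the Demazure and Weyl--Kac character formulas for the modules $V_\lambda$. To our knowledge, their irreducibility has remained open.

The second statement answers a question of Joseph \cite{J85}. It was known in finite type by work of Polo \cite{Po} and Mathieu \cite{M89,M90}, and for symmetric matrices by Joseph \cite{J06}, who used a positivity theorem of Lusztig. Gupta, Raghavan, and Viswanath \cite{GRV} record the symmetrizable case as expected. They also describe the multiplicity spaces of KK modules for all symmetrizable $\g$, and quote the crystal form of \eqref{e:rule} in that generality. Indeed, for symmetrizable $\g$ and over $\mathbb C$, the rule can be obtained from Kashiwara's global bases without Demazure flags. In that range our contribution is therefore the flag and the integral statements.

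Without symmetrizability there is no Casimir operator and no quantum group. We work instead in characteristic $p$, with the algebra $A$ dual to the hyperalgebra of $\mathfrak n^-$. A Frobenius splitting yields a basis of $A$ that respects Newton polytopes in all Bott--Samelson charts (\S\ref{s:adapted}). Its crystal is independent of $p$, and a rigidity statement follows: $A$ has no proper subalgebra stable under the splitting and a few natural operators (\S\ref{s:crystal}). In \S\ref{s:cover} we apply this to the subalgebra coming from an infinite cyclic cover of the Dynkin diagram, and so reduce irreducibility to the symmetrizable case. Demazure flags are constructed in \S\ref{s:flags}, and paths enter in \S\ref{s:paths}.

Several of the tools are borrowed. The use of Frobenius splittings for filtration problems is due to Mathieu \cite{M89,M90}. The splitting itself is the classical case of a map of Lusztig \cite[Chapter~35]{Lu}, as used by Kumar and Littelmann \cite{KL}. Our bases are relatives of good and perfect bases \cite{Mgood,BK,BKK}, and their defining property is a form of valuative independence \cite{CMMM,BL}. The crystal arguments follow Kashiwara \cite{Kas} and Kashiwara--Saito \cite{KS}. Proposition~\ref{p:levi} is a version of the combinatorial excellent filtration of \cite{LLM,J03}. Realising tensor products by adding a vertex is the thickening construction of \cite{Li,FH}. Passing to a covering is familiar from $\widehat{\mathfrak{sl}}_n\subset\mathfrak{gl}_\infty$ and from the unfolding of cluster algebras \cite{HL}.

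\section{Generalities on divided powers}\label{s:gen}
\noindent
In this section we define the integral forms by generators and relations. That they are torsion free will emerge only in Corollary~\ref{c:takeaway}.

\subsection{Notation}
The Cartan matrix is $(a_{ij})_{i,j\in I}$, with $I$ finite. The simple roots $\alpha_i$ and coroots $h_i$ satisfy $\alpha_j(h_i)=a_{ij}$, and $Q_+:=\sum\Z_{\geq0}\alpha_i$. All weights are integral. A \emph{word} is a finite sequence in $I$. It is \emph{long} for height $d$ if it contains every word of length $d$ as a subword.

\subsection{The ring $U$ and its modules}\label{ss:U}
Let $U'$ be the subring of the free associative $\mathbb Q$-algebra on the $f_i$ generated by the $f_i^{(n)}=f_i^n/n!$. Put $x_i(t):=\sum_{n\geq0}t^nf_i^{(n)}$. The identities $x_i(s)x_i(t)=x_i(s+t)$ are defining relations for $U'$. For $i\neq j$ put
\[
S_{ij}(s,t):=x_i(s)\,x_j(t)\,x_i(-s).
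\]
With $i$ and $j$ understood, call a series \emph{bounded} if it involves only monomials $s^mt^n$ with $m\leq|a_{ij}|n$. Let $\mathfrak S$ be the ideal generated by the coefficients of the $S_{ij}$ that violate this bound, and put $U:=U'/\mathfrak S$.

Products of bounded series are bounded, so $U$ is a Hopf algebra in which the $x_i(t)$ are group-like. It is graded by $Q_+$, with finitely generated pieces $U_\beta$, and has an anti-automorphism $*$ fixing the generators. Since $S_{ij}=\exp(t\,e^{s\ad f_i}f_j)$, we have $\mathbb C\otimes U=U\mathfrak n^-$.

For a weight $\xi$, regard $U'v_\xi$ as a lattice in the Verma module of the Lie algebra defined without Serre relations \cite[\S1.2]{Kac}. The series $y_i(z):=\sum z^ne_i^{(n)}$ fixes $v_\xi$. For $j\neq i$ and $\kappa=1+tz$ it satisfies
\begin{equation}\label{e:comm}
y_i(z)x_j(t)=x_j(t)y_i(z),\qquad y_i(z)x_i(t)=x_i(t/\kappa)\,\kappa^{h_i}\,y_i(z/\kappa).
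\end{equation}

\begin{lemma}
The operators $e_l^{(n)}$ descend to $M(\xi):=Uv_\xi$.
\end{lemma}
\begin{proof}
By \eqref{e:comm} it suffices to show that $y_l(z)S_{ij}(s,t)v$ is bounded modulo $\mathfrak Sv_\xi$ for every weight vector $v$. This is clear for $l\neq i,j$. In the other two cases \eqref{e:comm} gives
\begin{align*}
y_i(z)S_{ij}(s,t)&=S_{ij}(s/\kappa,\,t\kappa^{|a_{ij}|})\,y_i(z), &\kappa&=1+sz,\\
y_j(z)S_{ij}(s,t)&=S_{ij}(s,t/\kappa)\,x_i(s-s\kappa^{|a_{ji}|})\,\kappa^{h_j}y_j(z/\kappa), &\kappa&=1+tz.
\end{align*}
The first substitution turns $s^mt^n$ into $s^mt^n(1+sz)^{|a_{ij}|n-m}$, and so preserves boundedness. In the second line every factor is bounded modulo $\mathfrak S$. Indeed, the factor $x_i(\cdot)$ equals $1$ if $a_{ij}=0$, and otherwise involves only $s^mt^n$ with $m\leq n$.
\end{proof}

By a \emph{submodule} we mean a graded subgroup stable under all $e_i^{(n)}$ and $f_i^{(n)}$. For dominant $\lambda$, the sum of the $Uf_i^{(n)}v_\lambda$ over $i\in I$ and $n>\lambda(h_i)$ is a submodule of $M(\lambda)$. The quotient is the \emph{Weyl module} $\Delta(\lambda)$.

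Using $x_i(s)x_j(t)=S_{ij}(s,t)x_i(s)$, we can move all factors $x_i$ of a product to the right. This shows, for every $r\geq0$:
\begin{equation}\label{e:finite}
\text{in $U\big/\textstyle\sum_{n>r}Uf_i^{(n)}$, the $\alpha_i$-degree is bounded in terms of the other degrees.}
\end{equation}
In particular $\mathbb C\otimes\Delta(\lambda)$ is integrable, and so equals $V_\lambda$.

\subsection{Thickening}\label{ss:thick}
Fix dominant $\lambda$ and $\mu$. Enlarge $I$ to $\widehat I:=I\sqcup\{0\}$ by setting $a_{i0}=a_{0i}:=-\lambda(h_i)$. Let $\Lambda$ be a weight for $\widehat I$ with $\Lambda(h_0)=1$ and $\Lambda(h_i)=\mu(h_i)$ for $i\in I$. A hat marks objects attached to $\widehat I$, and a subscript $1$ marks the part of degree one in $f_0$.

\begin{lemma}\label{l:thick}
The map $uv_\lambda\otimes u'\mapsto(\ad u)(f_0)\,u'$ is an isomorphism $\Delta(\lambda)\otimes U\to\widehat U_1$. It induces an isomorphism $\Delta(\lambda)\otimes\Delta(\mu)\to\widehat\Delta(\Lambda)_1$ that commutes with $e_i^{(n)}$ and $f_i^{(n)}$ for $i\in I$, and takes $v_\lambda\otimes uv_\mu$ to $f_0uv_\Lambda$.
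\end{lemma}
\begin{proof}
The group $\widehat U_1$ is the free $U$-bimodule on $f_0$, modulo the relations $(\ad f_i^{(m)})f_0=0$ for $m>\lambda(h_i)$. (The series $S_{0i}$ contribute in degree one only if $\lambda(h_i)=0$, and then add nothing new.) As for any Hopf algebra, $u\otimes u'\mapsto(\ad u)(f_0)u'$ identifies $U\otimes U$ with the free bimodule. Here the left action on $U\otimes U$ is diagonal and the right action is on the second factor. The sub-bimodule generated by $f_i^{(m)}\otimes1$ is $Uf_i^{(m)}\otimes U$, which proves the first claim.

Dividing by the $\widehat U_1f_i^{(n)}$ with $n>\mu(h_i)$ gives the second isomorphism, which is $U$-linear. It commutes with $e_i^{(n)}$ on $v_\lambda\otimes\Delta(\mu)$, because $e_i^{(n)}$ commutes with $f_0$. This subgroup generates the tensor product over $U$, so \eqref{e:comm} finishes the proof.
\end{proof}

\subsection{The dual algebra and its Frobenius splitting}
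Fix a prime $p$, put $k:=\mathbb F_p$, and let $A:=\bigoplus_\beta A_\beta$ with $A_\beta:=\Hom(U_\beta,k)$. Elements of $A_\beta$ are said to have weight $-\beta$. For a word $\bi=(i_1,\dots,i_r)$ put
\[
x_\bi(t):=x_{i_1}(t_1)\cdots x_{i_r}(t_r),\qquad \phi_\bi:=\phi(x_\bi(t))\in k[t_1,\dots,t_r].
\]
The map $\phi\mapsto\phi_\bi$ is an algebra homomorphism, injective in heights $\leq d$ if $\bi$ is long for $d$. So $A$ is a commutative domain.

Let $\zeta_i\in A_{\alpha_i}$ be dual to $f_i$. Let $E_i^{(n)}$ and $E_i^{*(n)}$ be the transposes of left and right multiplication by $f_i^{(n)}$. Let $F_i^{(n)}$ be the transpose of $e_i^{(n)}$ acting on $M(0)=U$.

\begin{lemma}
The assignment $f_i^{(n)}\mapsto f_i^{(pn)}$ defines an endomorphism of $k\otimes U$.
\end{lemma}
\begin{proof}
The relations of $U'$ are preserved, since $\binom{pa}{pb}\equiv\binom ab$. It remains to consider $\sum_r(-1)^rf_i^{(m-r)}f_j^{(n)}f_i^{(r)}$ with $m>|a_{ij}|n$. Let $P_c$ be the coefficient of $s^ct^{pn}$ in $S_{ij}$. Then $P_c=0$ for $c>p(m-1)$, and $f_i^{(a)}f_j^{(pn)}=\sum_cP_cf_i^{(a-c)}$. So the image of the relation is
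\[
\sum_{c\leq p(m-1)}P_c\,f_i^{(pm-c)}\sum_r(-1)^r\binom{pm-c}{pr}.
\]
By Lucas's theorem the inner sum is $\sum_r(-1)^r\binom{m'}r$, where $m'=\lfloor m-c/p\rfloor\geq1$. So it vanishes.
\end{proof}

Let $\sigma:A\to A$ be the transpose of this endomorphism. One obtains $(\sigma\phi)_\bi$ from $\phi_\bi$ by replacing each monomial $t^{p\ba}$ by $t^\ba$ and deleting all other monomials. We have
\begin{equation}\label{e:sigma}
\sigma(\phi^p)=\phi,\qquad E_i^{(n)}\sigma=\sigma E_i^{(pn)},\qquad E_i^{*(n)}\sigma=\sigma E_i^{*(pn)}.
\end{equation}

\begin{definition}
A graded subalgebra $R\subseteq A$ is \emph{admissible} if it contains every $\zeta_i$ and is stable under $\sigma$ and all $E_i^{(n)}$, $E_i^{*(n)}$, $F_i^{(n)}$.
\end{definition}

\section{Adapted bases}\label{s:adapted}
\noindent
Fix an admissible algebra $R$. This section constructs the basis of $R$ on which everything else depends.

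\subsection{Types}
The \emph{type} $[\phi]$ of $\phi\in A$ is the family of the Newton polytopes of the $\phi_\bi$, as $\bi$ runs over all words. Types are ordered by inclusion. A \emph{degree function} is a map $\phi\mapsto\max\omega\cdot\ba$, where a word $\bi$ and an integer vector $\omega$ are fixed and $\ba$ runs over the exponents in $\phi_\bi$. Its value is $-\infty$ if $\phi_\bi=0$. Thus $[\phi]\leq[\psi]$ if and only if $\deg\phi\leq\deg\psi$ for every degree function.

A basis of a subspace $Y\subseteq A_\beta$ is \emph{adapted} if
\[
\deg\Big(\sum c_bb\Big)=\max\{\deg b\mid c_b\neq0\}
\]
for every degree function. Each subspace $\{\deg\leq c\}$ of $Y$ is then spanned by basis elements. We shall often use the following obvious fact:
\begin{equation}\tag{$*$}\label{e:basic}
\parbox{0.8\textwidth}{If a basis element lies in a sum of subspaces, each spanned by basis elements, then it lies in one of them.}
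\end{equation}
Let $Y_{\leq\tau}$ and $Y_{<\tau}$ be the spans of the elements of type $\leq\tau$ and $<\tau$. An adapted basis has exactly $\dim Y_{\leq\tau}/Y_{<\tau}$ members of type $\tau$. So any two adapted bases of $Y$ have the same types.

\begin{proposition}\label{p:adapted}
Every $R_\beta$ has an adapted basis, and its members have distinct types.
\end{proposition}
\begin{proof}
Put $Y=R_\beta$. This is a finite set, so finitely many degree functions suffice to compare the types of its elements. We claim:
\begin{equation}\label{e:claim}
\text{if $\phi=\sum_l\phi_l$ in $Y$, with $[\phi]=\tau$ and $[\phi_l]\not\geq\tau$ for all $l$, then $\phi\in Y_{<\tau}$.}
\end{equation}
Let $q=p^N$ and $\psi_l:=\sigma^N(\phi^{q-1}\phi_l)\in Y$. Then $\sum\psi_l=\phi$, and
\[
\deg\psi_l\leq\frac{(q-1)\deg\phi+\deg\phi_l}{q}.
\]
Degrees are integers or $-\infty$. So, for large $q$, each of our finitely many degree functions satisfies $\deg\psi_l\leq\deg\phi$. The inequality is strict whenever $\deg\phi_l<\deg\phi$. Hence $[\psi_l]<\tau$, which proves the claim.

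For each type $\tau$ of a non-zero element of $Y$, choose a complement $C_\tau$ to $Y_{<\tau}$ in $Y_{\leq\tau}$. The $C_\tau$ span $Y$, and non-zero elements of $C_\tau$ have type $\tau$. A non-trivial combination of two such elements loses a given vertex of a Newton polytope, so $\dim C_\tau\leq1$.

Now let $\psi=\sum\phi_\tau$ with $\phi_\tau\in C_\tau$, and let $\tau$ be maximal with $\phi_\tau\neq0$. Applying \eqref{e:claim} to $\phi_\tau=\psi-\sum_{\tau'\neq\tau}\phi_{\tau'}$ gives $[\psi]\geq\tau$. So the sum of the $C_\tau$ is direct, and their generators form an adapted basis.
\end{proof}

Fix adapted bases of all $R_\beta$, and let $\B$ be the set of types of their members. We use the same letter for a basis element and its type.

\subsection{Leading forms}\label{ss:leading}
Fix $i\in I$, and consider the algebra homomorphism
\[
\phi\mapsto P_\phi(s,s'):=\sum_{a,m}E_i^{(a)}E_i^{*(m)}\phi\;s^as'^m .
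\]
Evaluating its coefficients on $x_\bi(t)$ gives $\phi_{i\bi i}(s,t,s')$. We define types and adapted bases in $A[s,s']$ by Newton polytopes in all the variables $s,t,s'$. On $R_\beta$, the total degree of $P_\phi$ is a degree function (take $\bi$ long).

\begin{lemma}\label{l:leading}
Let $L_N$ be the space of degree $N$ parts of the $P_\phi$, for $\phi\in R_\beta$ with $P_\phi$ of total degree at most $N$. The leading forms of the $P_b$ of total degree $N$, for $b$ a basis element, form an adapted basis of $L_N$. The type of the leading form of $P_\phi$ depends only on $[\phi]$. The same holds for $P_\phi(s,0)$ and for $P_\phi(0,s')$.
\end{lemma}
\begin{proof}
The Newton polytopes in question lie on one side of the hyperplane of degree $N$. Taking the degree $N$ part intersects them with that hyperplane. This operation commutes with taking the convex hull of a union.
\end{proof}

\section{The crystal of an admissible algebra}\label{s:crystal}
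\noindent
We now give $\B$ a crystal structure and show that it depends on neither $R$ nor $p$. A reader interested mainly in irreducibility needs only Corollary~\ref{c:takeaway} from this section.

\subsection{The operators}
Let $\eps_i(\phi)$ and $\bar E_i\phi$ be the degree and the leading coefficient of $P_\phi(s,0)$. Then $\eps_i$ is additive on products, $\bar E_i$ is multiplicative, and $\eps_i(\bar E_i\phi)=0$ for $\phi\neq0$. Also $\eps_i(\zeta_i)=1$ and $\bar E_i\zeta_i=1$. Hence, with $a=\eps_i(\phi)$,
\begin{equation}\label{e:split}
\phi=\zeta_i^a\,\bar E_i\phi+\phi',\qquad\eps_i(\phi')<a .
\end{equation}
Define $\eps_i^*$ and $\bar E_i^*$ from $P_\phi(0,s')$. They have the same properties.

The operator $E_i^{(a)}$ maps $\{\eps_i\leq a\}$ onto $\{\eps_i\leq0\}$, since it takes $\zeta_i^a\psi$ to $\psi$ when $\eps_i(\psi)=0$. So, by Lemma~\ref{l:leading}, $\bar e_ib:=[\bar E_ib]$ belongs to $\B$, and $b\mapsto(\bar e_ib,\eps_i(b))$ is a bijection
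\[
\B\to\{b\in\B\mid\eps_i(b)=0\}\times\Z_{\geq0}.
\]
The fibres of $\bar e_i$ are the \emph{$i$-strings}, and $\bar e_ib$ is the \emph{top} of the string of $b$. Let $\tf_ib$ be the element of that string with $\eps_i$ greater by one. Put $\varphi_i(b):=\eps_i(b)+(\wt b)(h_i)$.

In the same way we get $\bar e_i^*$ and starred strings. We write $b=(b_0,m)_i$ when $\bar e_i^*b=b_0$ and $\eps_i^*(b)=m$.

\subsection{A lemma on $SL_2$}
Fix $i$ and drop it from the notation. Put
\[
R^\circ:=\{\phi\in R\mid\eps^*(\phi)\leq0\},\qquad Z:=\{\phi\in R^\circ\mid\eps(\phi)\leq0\}.
\]

\begin{lemma}\label{l:sl2}
Let $0\neq\phi\in Z$ be homogeneous, $n=(\wt\phi)(h_i)$, and $a\geq0$. There is a homogeneous $\psi\in R^\circ$ with $\eps(\psi)=a$ and $\bar E\psi=\phi$ if and only if $a\leq n$.
\end{lemma}
\begin{proof}
The subgroup $\sum_{r>0}Uf_i^{(r)}$ is a submodule of $M(0)$, so $R^\circ$ is stable under all $E^{(r)}$ and $F^{(r)}$. By \eqref{e:finite}, it is a sum of finite dimensional $SL_2$-modules. If $\psi$ exists, it has $h_i$-weight $n-2a$. The module it generates is spanned by the $F^{(r')}E^{(r)}\psi$, so its weights are at most $n$. By symmetry $2a-n$ is one of them, and hence $a\leq n$.

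Conversely, let $\Sigma$ be the set of pairs $(r,a)$ for which some homogeneous $\psi\in R^\circ$ has $\eps(\psi)=a$ and $\bar E\psi=\phi^r$. It is closed under addition. By \eqref{e:sigma}, $(pr,pa)\in\Sigma$ implies $(r,a)\in\Sigma$. Since $E^{(a)}F^{(a)}\phi=\binom na\phi$, it contains $(1,a)$ whenever $p\nmid\binom na$. So it contains $(1,0)$ and $(1,n)$.

Let $0<a<n$, and let $g$ be the largest power of $p$ dividing $n$. Then $(1,g)\in\Sigma$ by Lucas's theorem. For $q$ a large power of $p$, write $qa=cn+c'g$ with $0\leq c'<n/g$. Then $c+c'\leq qa/n+n\leq q$. So $(q,qa)\in\Sigma$, and therefore $(1,a)\in\Sigma$.
\end{proof}

\subsection{The tensor product rule}

\begin{proposition}\label{p:embed}
Let $b=(b_0,m)_i$.
\begin{enumerate}
\item If $j\neq i$, then $\eps_j(b)=\eps_j(b_0)$ and $\tf_jb=(\tf_jb_0,m)_i$.
\item We have $\eps_i(b)=\max\{\eps_i(b_0),\,m-(\wt b_0)(h_i)\}$, and
\[
\tf_ib=\begin{cases}(\tf_ib_0,m)_i&\text{if $m<\varphi_i(b_0)$,}\\ (b_0,m+1)_i&\text{otherwise.}\end{cases}
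\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $a=\eps_j(b)$, and suppose that $E_i^{*(m)}E_j^{(a)}b=0$. Since $\eps_i^*(\zeta_j)=0$, equation \eqref{e:split} writes $b$ as the sum of an element with $\eps_i^*<m$ and one with $\eps_j<a$. This contradicts \eqref{e:basic}. Hence $\bar e_j$ and $\bar e_i^*$ commute, $\bar e_i^*$ preserves $\eps_j$, and $\bar e_j$ preserves $\eps_i^*$. Assertion (1) follows.

(2) We drop the index $i$. Let $b\in R_\beta$, let $N$ be the total degree of $P_b$, and put $a=\eps(b_0)$. Clearly $N\geq a+m$. The starred form of \eqref{e:split} writes $b$ as $\zeta^m\bar E^*b$, which has total degree $a+m$, plus an element with $\eps^*<m$. So $N=a+m$ by \eqref{e:basic}. The same argument applies on the other side. Thus the terms of highest degree in $s'$ and in $s$ of the leading form of $P_b$ are respectively
\begin{equation}\label{e:ends}
\bar E\bar E^*b\;s^as'^m\qquad\text{and}\qquad\bar E^*\bar Eb\;s^{\eps(b)}s'^{\,N-\eps(b)} .
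\end{equation}

Next we compute $L_N$. Every element of $R$ is a sum $\sum_r\psi_r\zeta^r$ with $\psi_r\in R^\circ$. The leading form of $P_{\psi_r\zeta^r}$ is $\bar E\psi_r\,s^{\eps(\psi_r)}(s+s')^r$, and these forms cannot cancel for different $r$. Put $n=(N\alpha_i-\beta)(h_i)$ and $l=\min(n,N)$. By Lemma~\ref{l:sl2}, $L_N$ is the tensor product of $Z_{\beta-N\alpha_i}$ with the span of the $s^{a'}(s+s')^{N-a'}$ for $0\leq a'\leq l$. So it has the basis
\[
c\;s^{a'}s'^{\,l-a'}(s+s')^{N-l},\qquad c\in\B\cap Z_{\beta-N\alpha_i},\quad0\leq a'\leq l .
\]
This basis is adapted: that is clear without the common factor $(s+s')^{N-l}$, and the factor adds the same segment to every Newton polytope. By Lemma~\ref{l:leading}, its types are exactly those of the leading forms of the $P_b$.

Comparison with \eqref{e:ends} now shows that $b\mapsto(c,a,m)$, with $c=\bar e\bar e^*b$, is a bijection from $\B$ onto the triples with $c\in\B\cap Z$, $\;0\leq a\leq n=(\wt c)(h_i)$, and $m\geq0$. It also shows that
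\[
\eps(b)=a+\max(0,a+m-n),\qquad\bar eb=(c,\min(m,n-a))_i .
\]
Since $(\wt b_0)(h_i)=n-2a$, the first equality is the claimed formula for $\eps(b)$. By the second, $\tf$ raises $a+m$ by one while fixing $c$ and $\min(m,n-a)$. So it raises $a$ if $m<n-a=\varphi(b_0)$, and raises $m$ otherwise.
\end{proof}

\subsection{The takeaway from this section}
For dominant $\lambda$ put $\B(\lambda):=\{b\in\B\mid\eps_i^*(b)\leq\lambda(h_i)\text{ for all }i\}$.

\begin{corollary}\label{c:takeaway}
\leavevmode
\begin{enumerate}
\item The set $\B$, with $\wt$, $\eps_i$, $\tf_i$, $\eps_i^*$, and $\bar e_i^*$, is independent of $R$ and $p$.
\item The only admissible algebra is $A$.
\item The groups $U$ and $\Delta(\lambda)$ are free. They are therefore the usual divided power lattices in $U\mathfrak n^-$ and $V_\lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
An element $b\neq1$ has $\eps_i(b)>0$ for some $i$, and likewise for $\eps_i^*$. In particular, all of $\B$ is obtained from $1$ by applying the $\tf_j$.

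Fix a sequence $i_1,i_2,\dots$ in which every index recurs infinitely often. Write $b=(b_1,m_1)_{i_1}$, $b_1=(b_2,m_2)_{i_2}$, and so on. Eventually $b_r=1$, so the sequence $(m_r)$ is finitely supported and determines $b$. We have $1=(1,0)_j$ and $\tf_j1=(1,1)_j$. Hence Proposition~\ref{p:embed} computes $\eps_j(b)$ and the sequence of $\tf_jb$ from $(m_r)$, using only the Cartan matrix. So the set of sequences that occur, with $\wt$, $\eps_j$, and $\tf_j$, is independent of $R$ and $p$. The same proposition determines $\eps_i^*$ and $\bar e_i^*$ by induction along the $\tf_j$. This proves~(1).

Since $A$ is admissible, (1) gives $\dim R_\beta=\dim A_\beta$, which is (2). The graded dual of $k\otimes\Delta(\lambda)$ is the subspace of $A$ spanned by $\B(\lambda)$. So the graded pieces of $k\otimes U$ and $k\otimes\Delta(\lambda)$ have dimensions independent of $p$. They come from finitely generated groups, so (3) follows.
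\end{proof}

\section{Irreducibility via cyclic covers}\label{s:cover}
\noindent
The plan is to embed $V_\lambda$ isometrically in the corresponding module for a cover of the Dynkin diagram, and to repeat this until no cycles remain.

\subsection{The cover}
Fix an antisymmetric function $\delta:I\times I\to\{0,\pm1\}$. Put $\widetilde I:=I\times\Z$, and call $m$ the \emph{level} of $(i,m)$. Define a Cartan matrix on $\widetilde I$ by
\[
\tilde a_{(i,m),(j,n)}:=\begin{cases}a_{ij}&\text{if $n-m=\delta(i,j)$,}\\0&\text{otherwise.}\end{cases}
\]
A tilde marks the objects attached to it. Each of their graded pieces involves only finitely many vertices, so \S\ref{s:gen} applies to them.

\begin{example}
A triangle with $a_{21}=-2$ and all other off-diagonal entries $-1$ is not symmetrizable. If $\delta$ is non-zero on exactly one edge, its cover is an infinite path, which is symmetrizable.
\end{example}

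Put $\bx_i(t):=\prod_mx_{(i,m)}(t)$. The factors commute, and the coefficients lie in the completion $\prod_\gamma\widetilde U_\gamma$. Each $x_{(j,n)}$ commutes with all but at most one factor of $\bx_i$. So $\bx_i(s)\bx_j(t)\bx_i(-s)$ is a product of bounded series, and $x_i\mapsto\bx_i$ defines a homomorphism
\[
\iota:U\to\prod_\gamma\widetilde U_\gamma .
\]
Its transpose $\res:\widetilde A\to A$ is an algebra homomorphism, with $(\res\phi)_\bi=\phi(\bx_\bi(t))$.

\begin{proposition}\label{p:cover}
The map $\res$ is surjective for every $p$. Hence $\iota$ is injective.
\end{proposition}
\begin{proof}
By Corollary~\ref{c:takeaway}, it is enough to show that $R:=\res\widetilde A$ is admissible. Clearly $R$ is a graded subalgebra, contains the $\zeta_i$, and is stable under $E_i^{(n)}$ and $E_i^{*(n)}$.

Put $\mathbf y_i(z):=\prod_my_{(i,m)}(z)$. If a vertex $v$ is neither in nor adjacent to the support of $\gamma$, then $e_v^{(n)}$ kills $\widetilde U_{\gamma+n\alpha_v}v_0$ for $n>0$. So $\mathbf y_i$ acts on the completion of $\widetilde M(0)$, and its transpose acts on $\widetilde A$. Since $\sum_m\tilde a_{(i,m),(j,n)}=a_{ij}$, the $\bx_i$ and $\mathbf y_i$ satisfy \eqref{e:comm}. Thus $\iota$ intertwines $y_i$ with $\mathbf y_i$, and $R$ is stable under $F_i^{(n)}$.

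It remains to prove stability under $\sigma$. Let $\phi\in\widetilde A$ be homogeneous of height $pd$, with $d\geq1$. Choose a word $\bi=(i_1,\dots,i_r)$ that is long for $d$. Shifting levels does not change $\res\phi$. So we may assume that the weight of $\phi$ is supported in the levels $[r+d,L]$ for some $L$.

Let $G$ be the affine group scheme whose coordinate ring is the algebra $A$ of the finite matrix on $I\times[0,L]$. It has an endomorphism $\theta$ taking $x_{(i,m)}(t)$ to $x_{(i,m+1)}(t)$ for $m<L$, and $x_{(i,L)}(t)$ to $1$. As $\theta^{L+1}$ is trivial,
\[
\N(h):=\theta^L(h)\cdots\theta(h)\,h
\]
is an automorphism of the scheme $G$. Its inverse is the Lang map $g\mapsto\theta(g)^{-1}g$. Both maps preserve the grading by height, and
\begin{equation}\label{e:lang}
\N(hx)=\N(\theta(x)h)\,x\qquad(h,x\in G).
\end{equation}
Put $\psi:=\phi\circ\N$ and $\phi':=(\sigma\psi)\circ\N^{-1}$, so that $\phi'$ has height $d$. We show that $\res\phi'=\sigma\res\phi$.

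\emph{Step 1: $\phi'$ is supported in the levels $[r,L]$.} Let $v$ be a vertex of level less than $r+d$. Then $\phi$ is invariant under right translation by $x_v(t)$. By \eqref{e:lang}, this is equivalent to
\[
E_v^{*(a)}\psi=E_{\theta v}^{(a)}\psi\qquad\text{for all $a$.}
\]
By \eqref{e:sigma}, $\sigma\psi$ satisfies the same equations. So $\phi'$ is right invariant under $x_v(t)$, and so is each of its non-zero homogeneous components $\phi'_\gamma$.

Suppose that some connected component of the support of $\gamma$ lies entirely in levels less than $r+d$. Every monomial of degree $\gamma$ can be rewritten so as to end in a letter from that component. Then $\phi'_\gamma=0$, a contradiction. So each connected component reaches a level at least $r+d$. It has at most $d$ vertices, and adjacent vertices differ in level by at most $1$. This proves Step~1.

\emph{Step 2: comparison on the word $\bi$.} Put $h(t):=x_{(i_1,1)}(t_1)\cdots x_{(i_r,r)}(t_r)$. Then $\N(h(t))$ is a product of factors $x_{(i_l,l+n)}(t_l)$, ordered by decreasing $n$ and then by increasing $l$. Suppose that the factors indexed by $(l,n)$ and $(l',n')$ do not commute, with $l<l'$. Then $l'+n'\leq l+n+1$, so $n\geq n'$ and the first factor already stands to the left of the second. Therefore
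\[
\N(h(t))=\prod_{l=1}^r\ \prod_{m=l}^Lx_{(i_l,m)}(t_l).
\]
A function supported in the levels $[r,L]$ takes the same value here as at $\bx_\bi(t)$. Applying this to $\phi$ and $\phi'$ gives
\[
(\res\phi)_\bi=\psi(h(t)),\qquad(\res\phi')_\bi=(\sigma\psi)(h(t)).
\]
By the description of $\sigma$ on monomials, $(\res\phi')_\bi=(\sigma\res\phi)_\bi$. Since $\bi$ is long, $\res\phi'=\sigma\res\phi$.

So $R=A$, and $\iota$ is injective modulo every prime. As $U$ is free, $\iota$ is injective.
\end{proof}

\subsection{The contravariant form}
The real form $\mathbb R\otimes\Delta(\lambda)$ carries a unique symmetric bilinear form with $(v_\lambda,v_\lambda)=1$ for which $e_i$ is adjoint to $f_i$. Distinct weight spaces are orthogonal. For symmetrizable matrices this form is positive definite \cite[Theorem~9.11, Corollary~10.4, Theorem~11.7]{Kac}.

\begin{theorem}\label{t:irred}
For every generalised Cartan matrix and every dominant $\lambda$, the contravariant form is positive definite and $V_\lambda$ is irreducible. No non-zero ideal of $\g$ meets the Cartan subalgebra trivially.
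\end{theorem}
\begin{proof}
We work over $\mathbb R$. Given $\delta$, let $\tilde\lambda$ take the value $\lambda(h_i)$ at $(i,0)$ and $0$ at all other levels. Let $\widetilde V$ be the corresponding module, with generator $\tilde v$. The sums $\sum_me_{(i,m)}$ and $\sum_mf_{(i,m)}$ are finite on each vector of $\widetilde V$. They are adjoint to each other and satisfy the relations of $\g$. So $uv_\lambda\mapsto\iota(u)\tilde v$ is a well defined map $V_\lambda\to\widetilde V$ that preserves the forms.

This map is injective. To see this, extend $\delta$ by zero to the set $\widehat I$ of \S\ref{ss:thick}. If $uv_\lambda\neq0$, then $(\ad u)f_0\neq0$ by Lemma~\ref{l:thick}. By Proposition~\ref{p:cover} for $\widehat I$, the sum $\sum_m(\ad\iota(u))f_{(0,m)}$ is non-zero. Its terms are shifts of one another, so $(\ad\iota(u))f_{(0,0)}\neq0$. Under the adjoint action, $f_{(0,0)}$ satisfies the defining relations of $\tilde v$. Hence $\iota(u)\tilde v\neq0$.

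Now fix $d$. We prove positivity on the weight space $\lambda-\beta$ for all matrices, all dominant $\lambda$, and all $\beta$ of height $d$. This weight space and its form depend only on the subdiagram supporting $\beta$, which we may take to be all of $I$. We use downward induction on the number of its vertices, which is at most $d$. For a fixed number of vertices we use upward induction on the number of edges.

If the diagram has no cycle, the matrix is symmetrizable and we are done. Otherwise let $\delta$ be non-zero on one edge of a cycle and zero on all other edges. Our weight space embeds isometrically in the orthogonal sum of the weight spaces $\tilde\lambda-\gamma$ of $\widetilde V$, with $\gamma$ lying over $\beta$. The support of such a $\gamma$ maps onto $I$. If it has exactly $|I|$ vertices, then it has fewer edges than $I$, because the chosen cycle has no closed lift. So the induction hypothesis applies to every $\gamma$, and positivity follows.

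A proper submodule of $V_\lambda$ lies in the radical of the form, so $V_\lambda$ is irreducible. An ideal meeting the Cartan subalgebra trivially is the sum of two ideals $\mathfrak r^\pm\subseteq\mathfrak n^\pm$. Since $\mathfrak r^-V_\lambda$ is a proper submodule, it is zero. For $\lambda$ large, $u\mapsto uv_\lambda$ is injective on a given weight space of $U\mathfrak n^-$. So $\mathfrak r^-=0$, and $\mathfrak r^+=0$ by symmetry.
\end{proof}

\section{Demazure flags}\label{s:flags}
\noindent
From now on $R=A$. We show that Demazure modules have Demazure flags on restriction to a Levi subalgebra. The statement for tensor products then follows by thickening.

\subsection{Demazure modules and Demazure subsets}\label{ss:dem}
The \emph{Demazure module} $\Delta_w(\lambda)$ is generated, under the $e_i^{(n)}$, by a generator $v_{w\lambda}$ of the weight space $w\lambda$ of $\Delta(\lambda)$. We have the familiar identity
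\[
\sum_nf_i^{(n)}\Delta_w(\lambda)=\Delta_{\max(w,s_iw)}(\lambda).
\]
Indeed, by the commutation rules both sides are stable under all $e_j^{(n)}$ and $f_i^{(n)}$, and $v_{w\lambda}$ and $v_{s_iw\lambda}$ generate each other under these operators. So the span $\Delta_\bi(\lambda)$ of the coefficients of $x_\bi(t)v_\lambda$ is a Demazure module for every word $\bi$. It equals $\Delta_w(\lambda)$ if $\bi$ is a reduced word for $w$.

Put $\B_\bi:=\{b\in\B\mid b_\bi\neq0\}$, so that $\B_\emptyset=\{1\}$. Say that a set has the \emph{string property} if, whenever it contains an element of a string other than the top, it contains the whole string.

\begin{lemma}\label{l:dem}
\leavevmode
\begin{enumerate}
\item Let $Y$ be an ideal of $A$ that is spanned by basis elements and stable under all $E_i^{(n)}$, for a fixed $i$. A basis element $b$ lies in $Y$ if and only if $\bar E_ib$ does.
\item We have $b\in\B_{i\bi}$ if and only if $\bar e_ib\in\B_\bi$. Likewise $b\in\B_{\bi i}$ if and only if $\bar e_i^*b\in\B_\bi$. In particular $\B_\bi$ is independent of $p$.
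\item The set $\B_\bi$ has the string property, for both ordinary and starred strings.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), one direction is clear and the other follows from \eqref{e:split} and \eqref{e:basic}. For (2), apply (1) to $Y=\{\phi\mid\phi_{i\bi}=0\}$, and note that $\psi_{i\bi}=\psi_\bi$ when $\eps_i(\psi)=0$. Starred statements follow by applying $*$, which reverses words and takes adapted bases to adapted bases.

For (3), let $b=(b_0,m)_i$ be the top of a $j$-string. By Proposition~\ref{p:embed}, $b_0$ is also the top of a $j$-string, and $\bar e_i^*\tf_j^nb=\tf_j^{\min(n,d)}b_0$. Here $d=\infty$ if $j\neq i$, and $d=\varphi_i(b_0)-m\geq0$ if $j=i$. By (2), the string property therefore passes from $\B_\bi$ to $\B_{\bi i}$.
\end{proof}

For each $p$, the dual basis vectors indexed by $\B(\lambda)$ form a basis of $k\otimes\Delta(\lambda)$. We call a graded subgroup of $\Delta(\lambda)$ \emph{based on} $X\subseteq\B(\lambda)$ if, for every $p$, its image in $k\otimes\Delta(\lambda)$ is spanned by the vectors indexed by $X$. For example, $\Delta_\bi(\lambda)$ is based on $\B_\bi\cap\B(\lambda)$.

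The image of a based subgroup has graded dimension independent of $p$. So the subgroup is a direct summand, with character $\sum_{b\in X}e^{\lambda+\wt b}$. A sum of based subgroups is based on the union of the index sets. The intersection of two based subgroups is a direct summand, and counting ranks shows that it is based on the intersection of the index sets.

\subsection{Restriction to a Levi subalgebra: crystals}
Fix $J\subseteq I$, and mark objects attached to the submatrix on $J$ by a superscript $J$. We identify $\B^J$ with the set of elements of $\B$ whose weight is supported on $J$. Call $b\in\B$ \emph{$J$-highest} if $\eps_j(b)=0$ for all $j\in J$.

\begin{proposition}\label{p:levi}
Let $b$ be $J$-highest. There is a unique map $c\mapsto c\diamond b$ from $\B^J$ to $\B$, with $1\diamond b=b$, that commutes with $\tf_j$ and preserves $\eps_j$ for all $j\in J$. These maps are injective, and their images partition $\B$. Moreover:
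\begin{enumerate}
\item Let $\Lambda$ be dominant and $\nu=\Lambda+\wt b$. If $b\notin\B(\Lambda)$, then no $c\diamond b$ lies in $\B(\Lambda)$. Otherwise $\nu$ is dominant for $J$, and $c\diamond b\in\B(\Lambda)$ if and only if $c\in\B^J(\nu)$.
\item The set $\{c\mid c\diamond b\in\B_\bi\}$ is empty if $b\notin\B_\bi$. Otherwise it equals $\B^J_\bj$ for some word $\bj$ in $J$.
\end{enumerate}
\end{proposition}
\begin{proof}
Uniqueness is clear, and so is existence for $b=1$. Write $b=(b_0,m)_i$. By Proposition~\ref{p:embed}, $b_0$ is $J$-highest, and $d:=(\wt b_0)(h_i)-m\geq0$ if $i\in J$. Assuming that the map exists for $b_0$, we claim that the map for $b$ is
\begin{equation}\label{e:diamond}
c\diamond b=\begin{cases}(c\diamond b_0,\ m)_i&\text{if $i\notin J$,}\\
(c'\diamond b_0,\ m+r-r')_i&\text{if $i\in J$,}\end{cases}
\end{equation}
where $c=(c_0,r)_i$, $\;r'=\min(r,d)$, and $c'=(c_0,r')_i$. Choosing $i$ with $m>0$ then gives existence by induction on height, and \eqref{e:diamond} follows for every $i$.

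Regard the right side of \eqref{e:diamond} as a formal pair, with $\eps_j$ and $\tf_j$ defined by the formulas of Proposition~\ref{p:embed}. It suffices to check that it preserves $\eps_j$ and commutes with $\tf_j$, for then it lies in $\B$ because its value at $c=1$ does. Only the case $j=i\in J$ needs attention. Put $\varphi=\varphi_i(c_0)$ and $n_0=(\wt c_0)(h_i)$. The value of $\eps_i$ on the pair is
\[
\max\{\eps_i(c_0),\ r'-n_0,\ r+r'-d-n_0\}=\max\{\eps_i(c_0),\ r-n_0\}=\eps_i(c).
\]
Next, $\varphi_i(c'\diamond b_0)=\max(\varphi-2r',-r')+m+d$. So $\tf_i$ acts on the first entry of the pair exactly when $r-d<\max(\varphi-r',0)$.
\begin{itemize}
\item If $r<d$, this condition holds, $c'=c$, and $(\tf_ic)'=\tf_ic$.
\item If $d\leq r<\varphi$, it holds, $\tf_ic=(\tf_ic_0,r)_i$, and $\tf_i(c')=(\tf_ic_0,d)_i=(\tf_ic)'$.
\item If $r\geq\max(d,\varphi)$, it fails, and $\tf_ic=(c_0,r+1)_i$.
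\end{itemize}
In each case $\tf_i$ takes the pair for $c$ to the pair for $\tf_ic$. This proves the claim.

The map takes $j$-strings bijectively to $j$-strings, for $j\in J$. Repeated application of the $\bar e_j$ takes $c$ to $1$, and takes any element of $\B$ to a $J$-highest one. Injectivity and the partition statement follow.

By \eqref{e:diamond}, $\eps_i^*(c\diamond b)$ equals $m$ for $i\notin J$ and $m+\max(r-d,0)$ for $i\in J$. In the second case $\nu(h_i)=\Lambda(h_i)-m+d$. This gives (1).

For (2), use induction on the length of the word, the empty word being clear. Suppose that the set attached to $b_0$ and $\bi$ is $\B^J_\bj$. By Lemma~\ref{l:dem}\,(2) and \eqref{e:diamond}, the set attached to $b$ and $\bi i$ is $\B^J_\bj$ if $i\notin J$, and $\{c\mid c'\in\B^J_\bj\}$ if $i\in J$. If $d=0$, the latter set is $\B^J_{\bj i}$. If $d>0$, it is $\B^J_\bj$, by the string property for starred strings. Finally, if the set for $b_0$ and $\bi$ is empty, so is the set for $b$ and $\bi i$.
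\end{proof}

\subsection{Restriction to a Levi subalgebra: modules}

\begin{proposition}\label{p:filt}
Let $\Lambda$ be dominant. There is an enumeration $b_1,b_2,\dots$ of the $J$-highest elements of $\B(\Lambda)$, and a filtration $0=\F_0\subseteq\F_1\subseteq\cdots$ of $\Delta(\Lambda)$ by submodules for $J$, with the following properties, where $\nu_n=\Lambda+\wt b_n$.
\begin{enumerate}
\item $\F_n$ is based on $\bigcup_{l\leq n}\B^J(\nu_l)\diamond b_l$, and $\F_n/\F_{n-1}\cong\Delta^J(\nu_n)$.
\item The image of $\Delta_\bi(\Lambda)\cap\F_n$ in $\Delta^J(\nu_n)$ is a Demazure module if $b_n\in\B_\bi$, and is zero otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a sequence $i_1,i_2,\dots$ in which every index recurs infinitely often. For a finitely supported $\ba$, put $f^{(\ba)}:=f_{i_1}^{(a_1)}f_{i_2}^{(a_2)}\cdots$. Write $\ba\prec\ba'$ if $\ba$ has smaller sum than $\ba'$, or has the same sum and is lexicographically larger. The $\prec$-least $\ba$ with $b(f^{(\ba)})\neq0$ is
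\[
\str b:=\big(\eps_{i_1}(b),\ \eps_{i_2}(\bar e_{i_1}b),\ \dots\big).
\]
It determines $b$ and is independent of $p$. Enumerate the $b_n$ in increasing order of $\str b_n$, and put
\[
\F_n:=\sum_{\ba\preceq\str b_n}U^Jf^{(\ba)}v_\Lambda .
\]
This is a submodule for $J$, because the $e_j^{(r)}$ with $r>0$ decrease the sum of $\ba$.

Let $Y\subseteq A$ be the annihilator of $\sum_{\ba\preceq\str b_n}U^Jf^{(\ba)}$. Use the words $\bj\,(i_1,\dots,i_r)$ with $\bj$ a word in $J$, and vectors $\omega$ that vanish on $\bj$. On the finitely many exponents relevant to a given $A_\beta$, a suitable $\omega$ realises the order opposite to $\prec$. So $Y\cap A_\beta$ is cut out by upper bounds on degree functions, and $Y$ is spanned by basis elements.

Moreover $Y$ is an ideal, since $\ba\preceq\ba+\ba'$ always, and it is stable under $E_j^{(r)}$ for $j\in J$. By Lemma~\ref{l:dem}\,(1), $c\diamond b\in Y$ if and only if $b\in Y$. For $J$-highest $b$, this holds if and only if $\str b\succ\str b_n$. With Proposition~\ref{p:levi}\,(1), this shows that $\F_n$ is based on the stated set.

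By the same argument, the sum over $\ba\prec\str b_n$ is based on the same set as $\F_{n-1}$. It contains $\F_{n-1}$, and so equals it. Thus $\F_n/\F_{n-1}$ is generated over $U^J$ by $f^{(\str b_n)}v_\Lambda$, which is a highest weight vector of weight $\nu_n$ in the quotient. Being torsion free and integrable, $\F_n/\F_{n-1}$ is a quotient of $\Delta^J(\nu_n)$. The two have the same character, which proves (1).

The subgroup $(\Delta_\bi(\Lambda)\cap\F_n)+\F_{n-1}$ is based. So the image in (2) is a direct summand of $\Delta^J(\nu_n)$, and it is stable under the $e_j^{(r)}$. By Proposition~\ref{p:levi}\,(2), it is zero if $b_n\notin\B_\bi$. Otherwise it has the character of some $\Delta^J_\bj(\nu_n)=\Delta^J_u(\nu_n)$. It then contains the rank one weight space $u\nu_n$, and hence contains $\Delta_u^J(\nu_n)$. Both are direct summands of the same rank, so they are equal.
\end{proof}

\subsection{Tensor products}
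Let $K_\Z(\lambda,w,\mu)$ be the submodule of $\Delta(\lambda)\otimes\Delta(\mu)$ generated by $v_\lambda\otimes v_{w\mu}$. It equals $U\cdot(v_\lambda\otimes\Delta_w(\mu))$.

\begin{theorem}\label{t:flag}
Let the generalised Cartan matrix be arbitrary, and let $\lambda$ and $\mu$ be dominant. Then $\Delta(\lambda)\otimes\Delta(\mu)$ has an exhaustive filtration $0=\F_0\subseteq\F_1\subseteq\cdots$ whose quotients are Weyl modules $\Delta(\nu_n)$. For every $w\in W$ and every $n$, one of the following holds:
\begin{itemize}
\item the $n$th quotients of the induced filtrations on $v_\lambda\otimes\Delta_w(\mu)$ and on $K_\Z(\lambda,w,\mu)$ are both zero;
\item they are respectively a Demazure submodule of $\Delta(\nu_n)$ and all of $\Delta(\nu_n)$.
\end{itemize}
The terms of these filtrations are direct summands of the tensor product as a group. So the statement persists under base change to any commutative ring.
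\end{theorem}
\begin{proof}
Apply Proposition~\ref{p:filt} to $I\subseteq\widehat I$ and the weight $\Lambda$ of \S\ref{ss:thick}, and take the part of degree one in $f_0$. By Lemma~\ref{l:thick}, this gives a filtration of the tensor product.

Let $\bi$ be a reduced word for $w$. Then $v_\lambda\otimes\Delta_w(\mu)$ corresponds to $\widehat\Delta_{0\bi}(\Lambda)_1$. Its $n$th quotient is a Demazure module if $b_n\in\widehat\B_{0\bi}$, and is zero otherwise.

The KK module corresponds to the sum of the $\widehat\Delta_{\bj0\bi}(\Lambda)_1$ over all words $\bj$ in $I$. By Lemma~\ref{l:dem}\,(2) and Proposition~\ref{p:levi}\,(2), $c\diamond b_n$ lies in some $\widehat\B_{\bj0\bi}$ if and only if $b_n\in\widehat\B_{0\bi}$. So the KK module is based on the union of the sets $\B(\nu_n)\diamond b_n$ for the $b_n\in\widehat\B_{0\bi}$ of degree one. The theorem follows.
\end{proof}

\section{A path model and a decomposition rule for KK modules}\label{s:paths}
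\noindent
It remains to express the highest weights in Theorem~\ref{t:flag} by paths. This requires only a comparison of characters.

\subsection{Recall of facts about paths}
We use the root operators of \cite{L95} and quote two facts.
\begin{enumerate}
\item[(a)] The set $\paths_\mu\cup\{0\}$ is stable under the root operators. For $\pi\in\paths_\mu$, the end point $\pi(1)$ is an integral weight, and the local minima of $t\mapsto\pi(t)(h_i)$ are integers. See \cite[\S4]{L95} for symmetrizable matrices and \cite{JL} in general.
\item[(b)] The sets $\paths(\lambda,w,\mu)\cup\{0\}$ are stable under the root operators \cite[\S3.2]{KRV}. The proof given there uses only (a) and a result about arbitrary Coxeter systems \cite[\S2.6]{KRV}, so it applies to our $\g$.
\end{enumerate}
Call a path \emph{dominant} if it stays in the dominant chamber. The only dominant element of $\paths_\mu$ is the straight line $\pi_\mu$, as one sees from the initial direction. For a set $X$ of paths, put $\ch X:=\sum_{\eta\in X}e^{\eta(1)}$.

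Let $\eta_0,\dots,\eta_n$ be an $i$-string of LS paths, or of concatenations of two LS paths, with top $\eta_0$. The minimum of $\eta_r(t)(h_i)$ is $-r$, and $\eta_r(1)(h_i)=n-2r$. The lowering operator leaves a path unchanged up to the last time this minimum is attained. Therefore:
\begin{equation}\label{e:agree}
\text{$\eta_1,\dots,\eta_n$ agree up to the first time at which $h_i$ takes the value $-1$.}
\end{equation}
For LS paths, it follows that $\eta_1,\dots,\eta_n$ have a common initial direction $\tau$, and that $\eta_0$ has initial direction $\min(\tau,s_i\tau)$. Hence $\paths_\mu(w)$ has the string property. Also, if $s_iw>w$, then $\paths_\mu(s_iw)$ is the union of the $i$-strings whose tops lie in $\paths_\mu(w)$.

The sets $\B_\bi\cap\B(\mu)$ have the same two properties, by Lemma~\ref{l:dem}. By Proposition~\ref{p:levi}\,(1) with $J=\{i\}$, an $i$-string of $\B(\mu)$ whose top has weight $\nu$ in $\Delta(\mu)$ has $\nu(h_i)+1$ elements, just as for paths. The Demazure operator
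\[
e^\xi\mapsto\frac{e^\xi-e^{s_i\xi-\alpha_i}}{1-e^{-\alpha_i}}
\]
takes the character of a string, and also that of its top, to the character of the string. Induction on the length of $w$ thus recovers the Demazure character formula in the form
\begin{equation}\label{e:demazure}
\ch\Delta_w(\mu)=\ch\paths_\mu(w),\qquad\text{and hence}\qquad\ch\Delta(\mu)=\ch\paths_\mu .
\end{equation}

\subsection{An alternating sum}
Fix a weight $\rho$ with all $\rho(h_i)=1$. For dominant $\nu$ and $\chi=\sum\chi(\xi)e^\xi$, put
\[
m_\nu(\chi):=\sum_{x\in W}(-1)^{\ell(x)}\chi\big(x(\nu+\rho)-\rho\big).
\]
We use this for two kinds of $\chi$: those with finite support, and those that are $W$-invariant and supported in a translate of $-Q_+$. For the second kind the sum equals $\sum(-1)^{\ell(x)}\chi(\nu+\rho-x\rho)$, so it is finite for both.

A non-zero $\chi$ of the second kind has $m_\nu(\chi)\neq0$ for some $\nu$. Indeed, a maximal weight $\nu$ in its support is dominant, and $m_\nu(\chi)=\chi(\nu)$.

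The next lemma is Littelmann's cancellation argument \cite{L94,L95}.

\begin{lemma}\label{l:alt}
Let $X$ be a subset of $\paths_\mu$ or of $\paths_\lambda\star\paths_\mu$ with the string property, whose character is of one of the two kinds above. Then $m_\nu(\ch X)$ is the number of dominant paths in $X$ ending at $\nu$.
\end{lemma}
\begin{proof}
We count, with sign $(-1)^{\ell(x)}$, the pairs $(x,\eta)$ with $\eta\in X$ and $\eta(1)+\rho=x(\nu+\rho)$. If $\eta$ is dominant, then $x=1$.

Otherwise consider the first time at which some $h_i$ takes the value $-1$ on $\eta$, and choose the least such $i$ in a fixed order on $I$. Then $\eta=\eta_r$, with $r\geq1$, in an $i$-string $\eta_0,\dots,\eta_n$ contained in $X$. We have $\eta_{n+1-r}(1)+\rho=s_i(\eta_r(1)+\rho)$. By \eqref{e:agree}, the map $(x,\eta_r)\mapsto(s_ix,\eta_{n+1-r})$ is a sign reversing involution on the pairs with $\eta$ not dominant.
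\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
Let $\g$ be the Kac--Moody algebra of an arbitrary generalised Cartan matrix. Let $\lambda$ and $\mu$ be dominant integral weights, and let $w\in W$.
\begin{enumerate}
\item The group $K_\Z(\lambda,w,\mu)$ is a direct summand of $\Delta(\lambda)\otimes\Delta(\mu)$. It has a finite filtration by submodules whose quotients are the $\Delta(\lambda+\pi(1))$, one for each $\pi\in\paths_\mu^\lambda(w)$.
\item Over $\mathbb C$, the decomposition of the KK module into irreducibles is
\[
K(\lambda,w,\mu)\cong\bigoplus_{\pi\in\paths_\mu^\lambda(w)}V_{\lambda+\pi(1)} .
\]
\item Over any field, the set $\paths(\lambda,w,\mu)$ is a path model for the KK module:
\[
\ch K(\lambda,w,\mu)=\sum_{\eta\in\paths(\lambda,w,\mu)}e^{\eta(1)} .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $n_\nu$ be the number of $\pi\in\paths_\mu^\lambda(w)$ with $\lambda+\pi(1)=\nu$. By \eqref{e:demazure} and Lemma~\ref{l:alt}, $m_\nu$ takes the value $\delta_{\nu,\nu'}$ on every $\ch\Delta_u(\nu')$ and on $\ch\Delta(\nu')$.

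Since $\Delta_w(\mu)$ has finite rank, the second alternative of Theorem~\ref{t:flag} occurs for only finitely many $n$. It follows that the number of quotients $\Delta(\nu)$ in the filtration of $K_\Z(\lambda,w,\mu)$ is
\begin{equation}\label{e:count}
m_\nu\big(\ch K_\Z(\lambda,w,\mu)\big)=m_\nu\big(e^\lambda\ch\Delta_w(\mu)\big)=m_\nu\big(\ch(\pi_\lambda\star\paths_\mu(w))\big).
\end{equation}

The set $\pi_\lambda\star\paths_\mu(w)$ has the string property. Indeed, suppose that $\pi_\lambda\star\pi$ is not the top of its $i$-string. Then $\pi=\eta_r$ in an $i$-string of $\paths_\mu$, with $r>\lambda(h_i)$, and this string lies in $\paths_\mu(w)$. The string of $\pi_\lambda\star\pi$ consists of the $\pi_\lambda\star\eta_{r'}$ with $r'\geq\lambda(h_i)$. So, by Lemma~\ref{l:alt}, the number \eqref{e:count} is $n_\nu$. This proves (1).

By Theorem~\ref{t:irred}, $V_\lambda\otimes V_\mu$ carries a positive definite Hermitian form for which $e_i$ is adjoint to $f_i$. So the filtration in (1) splits over $\mathbb C$. Its quotients are irreducible by the same theorem, which proves (2).

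By (b), the set $\paths(\lambda,w,\mu)$ is a union of strings, so its character is $W$-invariant. A dominant element of $\paths_\lambda\star\paths_\mu$ has the form $\pi_\lambda\star\pi$, with $\lambda+\pi(t)$ dominant for all $t$. Let $\tau'$ be the minimal lift of the initial direction of $\pi$. Then $\tau'\mu$ is dominant for $W_\lambda$, so $\tau'$ is minimal in $W_\lambda\tau'W_\mu$, and $\weyl(\pi_\lambda\star\pi)=\tau'$.

The dominant elements of $\paths(\lambda,w,\mu)$ are therefore the $\pi_\lambda\star\pi$ with $\pi\in\paths_\mu^\lambda(w)$. By Lemma~\ref{l:alt}, $m_\nu(\ch\paths(\lambda,w,\mu))=n_\nu$. Thus $\ch K_\Z(\lambda,w,\mu)-\ch\paths(\lambda,w,\mu)$ is of the second kind and is killed by every $m_\nu$, so it vanishes. As $K_\Z(\lambda,w,\mu)$ is a direct summand, its base change to any field is the KK module over that field. This proves (3).
\end{proof}

\begin{remark}
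For symmetrizable $\g$, the theorems on PRV components in \cite[\S8]{KRV} assume ``finite type or symmetric'' only in order to use \eqref{e:rule}. They therefore hold for all symmetrizable $\g$. The presentation of KK modules in \cite{GRV} carries the same hypothesis, which its authors attribute to the use of Demazure flags. Theorem~\ref{t:flag} supplies these flags.
\end{remark}

\end{document}
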